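# The Maulik–Okounkov quantum loop group of a symmetric quiver with potential

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

### Previous results

K-theoretic stable envelopes on Nakajima varieties give $R$-matrices, whose coefficients generate the Maulik–Okounkov quantum loop group [MO, OS]. In affine type $A$, Zhu [Z1] identified its positive half with that of the quantum toroidal algebra, which is a preprojective K-theoretic Hall algebra.

For any quiver, Neguț [N] embedded the doubled preprojective Hall algebra in the quantum loop group and reduced surjectivity to a conjecture. The strongest previous result is Zhu's isomorphism for all quivers [Z2], which also treats integral forms and coproducts. The cohomological analogue is due to Botta–Davison [BD] and Schiffmann–Vasserot [SV].

All these results concern one family of quivers with potential: tripled quivers with their canonical cubic potential. Cao, Okounkov, Zhou and Zhou [COZZ1] constructed stable envelopes for every symmetric quiver with potential. In cohomology they map the doubled *spherical* Hall algebra to the resulting Yangian, compute examples, and conjecture a Hall-theoretic description in general [COZZ2]. Extending the K-theoretic isomorphism to this setting is posed as a problem in the introduction of [Z2].

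### New results

Let $Q$ be any symmetric quiver and $W$ any potential. Let $T_0$ be any torus, possibly trivial, that scales the arrows and preserves $W$. Put $T=T_0\times\mathbb C^*$, where the last factor acts only on framings. Let $\Bbbk$ be the representation ring of $T$ and $\mathbb F$ its fraction field.

Each framing $w$ gives a module $\mathbb V(w)$ over the critical K-theoretic Hall algebra $\mathcal A^+$. For two framings and a generic slope $s$, the geometric $R$-matrix has a Gauss decomposition
$$R^s(u)=J_-^s(u)^{-1}H(u)J_+^s(u).$$
A *coefficient* of such an operator is obtained by taking a matrix element in the second (auxiliary) factor, expanding at $u=0$ or $u=\infty$, and extracting one power of $u$. It is an element of $\prod_w\operatorname{End}\mathbb V(w)$. Full definitions are in §§2–4.

**Theorem A (positive half, without localization).** *The $\Bbbk$-algebra $\mathcal A^+$ acts faithfully on $\bigoplus_w\mathbb V(w)$. Its image is exactly the span of the coefficients of $J_+^s$, over all auxiliary framings and generic slopes. This holds both in topological critical K-theory and for Grothendieck groups of matrix factorizations.*

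The whole quantum group requires a Künneth formula, which can fail for Grothendieck groups of matrix factorizations. So the next theorem uses the topological theory, over $\mathbb F$. Let $\mathcal A^-$ be the opposite of the Hall algebra with dual supports, and let $\mathcal A^0$ be the algebra of tautological classes. Let $U_s$ be generated by the coefficients of $R^s$ and the algebra $\mathcal Z\subset\mathcal A^0$ of central framing scalars.

**Theorem B (the whole algebra).** *For every generic $s$, multiplication gives isomorphisms*
$$\mathcal A^+_{\mathbb F}\otimes\mathcal A^0\otimes\mathcal A^-\ \xrightarrow{\ \sim\ }\ U_s\ \xleftarrow{\ \sim\ }\ \mathcal A^-\otimes\mathcal A^0\otimes\mathcal A^+_{\mathbb F}.$$
*In particular, $U_s$ does not depend on $s$. The coefficients of the raising wall $R$-matrices generate $\mathcal A^+_{\mathbb F}$. If $\mathrm{ev}$ denotes evaluation on all vacuum vectors, then $U_s/\ker(\mathrm{ev})\cong\mathcal A^+_{\mathbb F}\otimes\mathcal Z$.*

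The last two statements correspond to the two descriptions of the positive half in [Z1]. We assume nothing about spherical generation, purity, torsion, or properness of fixed loci. The theorems concern algebra structures; we do not compare coproducts.

The main step is Proposition 4, which expresses the entire Gauss factor $J_+$ through the Hall action.

## 2. Setting

### Framed quivers

Let $I$ be the vertex set, let $a_{ij}=a_{ji}$ count the arrows $i\to j$, and put $C=(a_{ij}-\delta_{ij})$. Write $t_e$ for the weight of an arrow $e$, and $y$ for the character of the last factor of $T$.

A *framing* $w$ includes $T$-modules $D_i^{\rm in},D_i^{\rm out}$ of equal dimension $w_i$. For $\dim V=v$, set
$$\operatorname{Rep}(v,w)=\bigoplus_{e:i\to j}t_e\operatorname{Hom}(V_i,V_j)\oplus\bigoplus_i\big(\operatorname{Hom}(D_i^{\rm in},V_i)\oplus\operatorname{Hom}(V_i,D_i^{\rm out})\big).$$
Call the framing maps $A_i,B_i$. The framing also includes a $T$-invariant polynomial $g$, without constant term, in the entries of the maps $B_jpA_i$, where $p$ runs over paths. Put $f=\operatorname{tr}W+g$.

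Let $G_v=\prod GL(V_i)$, let $\mathfrak X(v,w)=[\operatorname{Rep}(v,w)/G_v]$, and let $\mathfrak M_n=\mathfrak X(n,0)$. Let $j:X(v,w)\hookrightarrow\mathfrak X(v,w)$ be the locus where the images of the $A_i$ generate $V$. It is a smooth variety, projective over $\operatorname{Rep}/\!/G_v$.

Framings are added by adding their spaces and their polynomials. The framing $uw$ is obtained by twisting all spaces of $w$ by a character $u$. We identify $X(v,uw)$ with $X(v,w)$, so that its tautological bundle is $uV$.

### Critical K-theory

Every space below is a smooth quotient stack $\mathcal Y=[Y/G]$ over an affine base $\mathfrak B$, from which $f$ is pulled back. For $\mathfrak X(v,w)$ the base is $\operatorname{Rep}/\!/G_v$. When several framed representations are multiplied, we also take the quotient by the torus rescaling their framings. Direct sum then gives finite maps of bases, and Hall correspondences commute with the maps to the bases.

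Consider closed semialgebraic subsets of $\mathfrak B$ that are stable under the compact torus. Let $\Phi$ consist of those on which $\operatorname{Re}f$ is bounded below. Let $\Phi^\vee$ consist of those meeting each member of $\Phi$ in a compact set. Define
$$K(\mathcal Y)=\varinjlim_{Z\in\Phi}K^*_{G\times T}(Y,Y\smallsetminus Y_Z),$$
where $Y_Z$ is the preimage of $Z$, and $K^*$ is topological K-theory, equivariant for a maximal compact subgroup. Define $K^\vee$ in the same way from $\Phi^\vee$. This is the K-theoretic form of the rapid decay cohomology used in [KS]. The groups are $\mathbb Z/2$-graded, and Koszul signs are understood throughout. Finite maps of bases do not change the groups.

We use the standard operations of K-theory with supports: pullback, products, pushforward along maps proper on supports, and the Thom isomorphism. They satisfy the base change, projection and self-intersection formulas.

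A *kernel* is an equivariant perfect complex on $\mathcal Y\times X$ whose support lies in $\mathcal Y\times_{\mathfrak B}X$ and is proper over $\mathcal Y$. Kernels act on $K$ and $K^\vee$, compatibly with convolution.

If $X$ is proper over its base, multiplication and pushforward give contractions
$$K^\vee(X)\otimes K(\mathcal Y\times X)\to K(\mathcal Y),\qquad K(X)\otimes K^\vee(\mathcal Y\times X)\to K^\vee(\mathcal Y).$$
The support conditions follow from the definitions, since $\operatorname{Re}f$ is bounded above on members of $\Phi^\vee$.

**Lemma 1.** *Let $X,X'$ be products of varieties $X(v,w)$. Over $\mathbb F$, the space $K(X)$ is finite dimensional and its pairing with $K^\vee(X)$ is perfect. Moreover, $K(X)\otimes K(X')\cong K(X\times X')$ over $\mathbb F$.*

*Proof.* Localization and the Chern character reduce this to the same statements for rational cohomology of $Y=X^T$. By Hardt's triviality theorem, for $c\gg0$ the set $Y_c=\{\operatorname{Re}f\le-c\}$ is semialgebraically a product with $(-\infty,-c]$. So cohomology with supports in $\Phi$ is the finite dimensional space $H^*(Y,Y_c)$. The Künneth statement is the Thom–Sebastiani isomorphism for rapid decay cohomology [KS, §4].

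By Poincaré duality, cohomology with supports in $\Phi^\vee$ is $\varinjlim_{Z\in\Phi^\vee}H_*^{BM}(Y_Z)$. Truncation maps this group to $H_*(Y,Y_c)$. The map is surjective, because a relative cycle can be prolonged along the product structure. It is injective, because a cycle inside $Y_c$ bounds the chain swept out by pushing it to $-\infty$. Both constructions have supports in $\Phi^\vee$. This proves perfectness. ∎

### Hall products

For framed representations $S,P$, either of which may have zero framing, put
$$N(S,P)=\sum_{e:i\to j}t_e\operatorname{Hom}(S_i,P_j)+\sum_i\Big(\operatorname{Hom}(D^{\rm in}_{S,i},P_i)+\operatorname{Hom}(S_i,D^{\rm out}_{P,i})-\operatorname{Hom}(S_i,P_i)\Big).$$
Set $c(S)=w_S+C\dim S$ and
$$L(S,P)=\prod_i(\det P_i)^{c_i(S)}(\det D^{\rm out}_{P,i})^{\dim S_i}.$$
Write $e(N)=\Lambda_{-1}N^\vee$, and let $(M|M')=\prod(x-x')$, over the Chern roots of $M$ and $M'$. Then
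$$E(S,P):=L(S,P)\,e(N(S,P))=\prod_{e:i\to j}(P_j|t_e^{-1}S_i)\prod_i\frac{(P_i|D^{\rm in}_{S,i})(D^{\rm out}_{P,i}|S_i)}{(P_i|S_i)}.$$
Both $L$ and $E$ are multiplicative in each argument.

The stack of extensions $0\to S\to V\to P\to0$ has a map $q$ recording $(S,P)$ and a proper map $p$ recording $V$. Define $m(\gamma)=p_*q^*(L\gamma)$ and $a*b=m(a\boxtimes b)$. This is the associative Hall product of [KS, P], twisted by $L$.

A quotient of a stable representation is stable. Therefore
$$\mathcal A^+=\bigoplus_nK(\mathfrak M_n)\quad\text{acts on}\quad\mathbb V(w)=\bigoplus_vK(X(v,w)).$$
Denote the vacuum vector, in degree $0$, by $\varnothing$. In the same way, $\mathcal A^\vee=\bigoplus_nK^\vee(\mathfrak M_n)$ acts on $\mathbb V^\vee(w)=\bigoplus_vK^\vee(X(v,w))$. We use the pairing
$$\langle\alpha,\xi\rangle=\chi\big(X,L(V,V)^{-1}\alpha\,\xi\big).$$
By Lemma 1, $\mathcal A^-=(\mathcal A^\vee_{\mathbb F})^{\rm op}$ acts on $\mathbb V(w)_{\mathbb F}$ by adjoints $b^\dagger$.

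Let $p_k$, for $k\neq0$, denote power sums of Chern roots. Let $\mathcal Z$ be the $\mathbb F$-algebra of operators generated by
$$(-1)^{w_i},\qquad\det(D_i^{\rm out}-D_i^{\rm in})^{\pm1},\qquad p_k(D_i^{\rm out}-D_i^{\rm in}).$$
Let $\mathcal A^0$ be generated by $\mathcal Z$, the $p_k(V_i)$, and the operators $(\pm t)^{v_i}$ for characters $t$ of $T$. The projection formula gives
$$[p_k(V_i),a]=p_k(S_i)a\qquad(a\in\mathcal A^+\text{ or }\mathcal A^\vee),\tag{1}$$
where the product on the right is taken on $\mathfrak M_n$. Hence, over $\mathbb F$, we have $\mathcal A^0\mathcal A^\pm_n=\mathcal A^\pm_n\mathcal A^0$ in each degree.

**Lemma 2.** *Suppose the total framing is $\sum u_kw_k$, with each summand assigned to $S$ or to $P$. Let $\iota$ be the inclusion of the fixed locus $\bigsqcup\prod_kX(v_k,w_k)$. Then*
$$\iota^*j^*m(\gamma)=\sum\Big(\boxtimes_k\,j^*m\Big)\Big(\prod_{k\ne l}E(S_k,P_l)\cdot\gamma|_{S=\oplus S_k,\ P=\oplus P_k}\Big).$$
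*The sum is over splittings of the dimension vectors, and $S_k,P_k$ have weight $u_k$. The formula holds in each of the following senses:*

- *for $w_1+uw_2$, as Laurent series at $u=0$ or $u=\infty$;*
- *over $\mathbb F$, for $u_k=y^{n_k}$ with exponents outside finitely many hyperplanes, which depend on the framings and dimension vectors.*

*Proof.* Over the stable locus, the extension stack is a smooth variety. Its fixed locus is the disjoint union of the products of the extension varieties for the summands. The virtual normal bundle of $p$ is $N(S,P)$, with moving part $\sum_{k\ne l}N(S_k,P_l)$. The formula is thus the localization formula for $p_*$, combined with multiplicativity of $L$.

Localization is valid here because it follows, by the projection and self-intersection formulas, from Thomason's identity $1=\iota_*(1/e(\text{normal bundle}))$ in ordinary equivariant K-theory [T]. ∎

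## 3. Windows and stable envelopes

Call $s\in\mathbb R^I$ *generic* if $s\cdot n\notin\mathbb Q$ for all $0\ne n\in\mathbb N^I$. In the real weight space of $G_v$, put
$$\delta=\sum_i\big(s_i+\tfrac12c_i(V)\big)\det\nolimits_i,\qquad\Sigma=\sum_{\beta\in\operatorname{wt}\operatorname{Rep}}[-\beta/4,\beta/4].$$
Call the irreducible representation $\Gamma_\chi$ of highest weight $\chi$ *admissible* if $\chi+\rho\in\delta+\Sigma$. Equivalently, for every cocharacter $\nu$ with weights $0,1$ on $V$, the $\nu$-weights of $\Gamma_\chi$ lie in
$$\big[\langle\nu,\delta\rangle-r_\nu/2,\ \langle\nu,\delta\rangle+r_\nu/2\big],\qquad r_\nu=\dim\operatorname{Rep}^{\nu>0}-\dim\mathfrak g^{\nu>0}.\tag{2}$$

We use the following theorem of Halpern-Leistner and Sam [HLS, §2 and Theorem 3.2], which builds on [ŠVdB].

> If $X=X(v,w)$ is nonempty, then $j^*$ is derived fully faithful on the admissible bundles $\Gamma_\chi\otimes\mathcal O$, and their sum restricts to a tilting generator on $X$.

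Its hypotheses hold here. The representation $\operatorname{Rep}$ is self-dual, and semistability equals stability for the maximal torus. No lattice point lies on the boundary of the window, because the endpoints in (2) are irrational for $\nu\ne0$.

For a smooth variety $Y$ with torus action, let $\mathbb W_Y$ be the localizing subcategory of equivariant complexes on $\mathfrak X\times Y$ generated by the $\Gamma_\chi\boxtimes\mathcal E$, with $\Gamma_\chi$ admissible and $\mathcal E$ perfect. Restriction to $X\times Y$ is fully faithful on these compact generators and takes them to compact generators. It is therefore an equivalence from $\mathbb W_Y$ onto the equivariant derived category of $X\times Y$.

Let $\mathcal P\in\mathbb W_X$ be the perfect complex extending $\mathcal O_\Delta$. For a $G_v$-invariant function $\phi$, the element $\phi\otimes1-1\otimes\phi$ acts by zero on $\mathcal O_\Delta$, and hence on $\mathcal P$. So $\mathcal P$ is a kernel. It defines
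$$\Psi:K(X)\to K(\mathfrak X),\qquad j^*\Psi=\mathrm{id},$$
and likewise for $K^\vee$. Full faithfulness gives $\Psi j^*\mathcal Q=\mathcal Q$ for every kernel $\mathcal Q\in\mathbb W_Y$.

For the framing $w_1+uw_2$, define
$$\operatorname{Stab}^s_+(\xi\boxtimes\beta)=j^*(\Psi\beta*\Psi\xi),\qquad\operatorname{Stab}^s_-(\xi\boxtimes\beta)=j^*(\Psi\xi*\Psi\beta).$$
This is the construction of stable envelopes in [COZZ1, §§1.4–1.5], where it is shown to agree with the axiomatic definition. We have only normalized it by the line bundle $L$, which plays the role of a polarization.

Write $1,2$ for the two framed summands on a fixed component $F=X(v_1,w_1)\times X(v_2,w_2)$. There $E(2,1)$ and $E(1,2)$ are polynomials in $u$ with invertible constant and leading terms. Their degree is
$$r_F=w_2\cdot v_1+w_1\cdot v_2+v_1\cdot Cv_2.$$
Define $J^s_\pm$ and $H$ by
$$\iota^*\operatorname{Stab}^s_+=E(2,1)J^s_+,\qquad\iota^*\operatorname{Stab}^s_-=E(1,2)J^s_-,\qquad H=\frac{E(2,1)}{E(1,2)}.$$
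Put $\ell(F)=2w_2\cdot v_2+v_2\cdot Cv_2$, which is the $u$-weight of $L(2,2)$. Put $\theta_s(F)=s\cdot v_2+\ell(F)/2$.

The next lemma is the standard window calculation (compare [ŠVdB, PT, COZZ1]), in our normalization.

**Lemma 3.** *(a) We have $\Psi\operatorname{Stab}_+(\xi\boxtimes\beta)=\Psi\beta*\Psi\xi$, and likewise for $\operatorname{Stab}_-$.*

*(b) The block of $J^s_\pm$ from $F$ to $F'$ is $O(u^{\theta_s(F')-\theta_s(F)})$, both at $u=0$ and at $u=\infty$.*

*Proof.* (a) Decompose $\operatorname{Rep}=\operatorname{Rep}_0\oplus\operatorname{Rep}_-\oplus\operatorname{Rep}_+$, where $\operatorname{Rep}_-$ consists of the maps from the subobject $S$ to the quotient $P$. Choose the positive roots to include those of $\bigoplus_i\operatorname{Hom}(S_i,P_i)$. Writing weights additively, we have
$$\det N=c(S)\cdot\det\nolimits_P-c(P)\cdot\det\nolimits_S,\qquad L=c(S)\cdot\det\nolimits_P.$$
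Hence $\delta_S+\delta_P=\delta+\frac12\det N-L$.

Take admissible highest weights for $S$ and $P$, with sum $\chi$. By the Koszul resolution and Borel–Weil–Bott, the Hall product of the two bundles is built from shifts of bundles $\Gamma_\mu\otimes\mathcal O$. Here $\mu+\rho$ is Weyl conjugate to $\chi+L-\sigma+\rho$, for a partial sum $\sigma$ of the weights of $\operatorname{Rep}_-$. Now
$$\chi+L-\sigma+\rho-\delta=(\chi+\rho_S+\rho_P-\delta_S-\delta_P)+\big(\tfrac12\det\operatorname{Rep}_--\sigma\big).\tag{3}$$
The first term lies in the part of $\Sigma$ coming from $\operatorname{Rep}_0$. The second lies in the part coming from $\operatorname{Rep}_-\oplus\operatorname{Rep}_+$. So $\Gamma_\mu$ is admissible, and the kernel of $\Psi*\Psi$ lies in $\mathbb W_F$. This proves (a).

(b) Repeat the calculation for $\widehat G=G_v\times\mathbb C^*_u$, for which $\operatorname{Rep}$ is again self-dual. Let $\lambda_F$ scale the second summand together with its framing. The generators used in (a) have $\lambda_F$-weight zero.

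Extend $\delta$ to a weight $\widehat\delta$ of $\widehat G$ so that $\widehat\delta+\frac12\det N-L$ has $\lambda_F$-weight zero. For either sign this means $\langle\lambda_F,\widehat\delta\rangle=r_F/2$. A weight orthogonal to $\lambda_F$ is determined by its restriction to $G_v$, so the argument following (3) applies to $\widehat G$.

The estimate (2) for $\lambda_{F'}$ now shows that the $u$-degrees of $\operatorname{Stab}_\pm|_{F'\times F}$ lie within $r_{F'}/2$ of
$$r_F/2+\big(s+c(V)/2\big)\cdot(v_2'-v_2).$$
Divide by $E$, and use $c(V)\cdot v_2-r_F=\ell(F)-w_2\cdot v$. ∎

## 4. The Gauss factors

For $\beta\in K(X(v,w))$ and $0\le n\le v$, define
$$\kappa_n(\beta)=\frac{(\Psi\beta)|_{u^{-1}S\oplus V'}}{E(uV',S)}\ \in\ K\big(\mathfrak M_n\times X(v-n,w)\big)((u^{\mp1})).$$
Here $S$ is the unframed representation on $\mathfrak M_n$, and $V'$ is the framed representation on $X(v-n,w)$. The numerator is the pullback under direct sum. Note that $\kappa_0(\beta)=\beta$.

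**Proposition 4.** *In both $K$ and $K^\vee$,*
$$J_+(\xi\boxtimes\beta)=\sum_n\kappa_n(\beta)*\xi,$$
*where the factor $\mathfrak M_n$ acts on $\xi$. Consequently the matrix element $(J_+)_{\alpha\beta}$ is the action of the series $\langle\alpha,\kappa_n(\beta)\rangle$, where $n=\deg\beta-\deg\alpha$. The coefficients of this series lie in the Hall algebra and do not depend on the module containing $\xi$.*

*Proof.* Apply Lemma 2 to $\Psi\beta\boxtimes\Psi\xi$. The summand $S_2$ contains the image of the second framing. Stability therefore forces $S_2$ to be the whole second summand, and $P_2=0$. The representation $P_1$ is stable, so $\Psi\xi$ restricts to $\xi$.

The only remaining factor in Lemma 2 is
$$E(S_2,P_1)=E(2,1)/E(2,S_1).$$
By the projection formula, $E(2,1)$ comes out of the pushforward. It cancels the factor in the definition of $J_+$. Finally, $\Psi\beta$ is evaluated on $u^{-1}(S_1\oplus uV')$, because its framing has been twisted by $u$. This gives $\kappa_n(\beta)$ with $n=\dim S_1$. ∎

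Thus $J_+$ is unitriangular and lowers $v_2$. Symmetrically, $J_-$ is unitriangular and raises $v_2$. By Lemma 1 and localization, we obtain a matrix over $\mathbb F(u)$:
$$R^s=(\operatorname{Stab}^s_-)^{-1}\operatorname{Stab}^s_+=(J^s_-)^{-1}HJ^s_+.\tag{4}$$

For three framings, write $\operatorname{Stab}_{abc}=j^*(\Psi_a*\Psi_b*\Psi_c)$. Lemma 3(a) and associativity give $\operatorname{Stab}_{bac}=\operatorname{Stab}_{abc}R_{ab}$ and $\operatorname{Stab}_{acb}=\operatorname{Stab}_{abc}R_{bc}$. Computing $\operatorname{Stab}_{123}^{-1}\operatorname{Stab}_{321}$ in two ways gives the Yang–Baxter equation
$$R_{12}R_{13}R_{23}=R_{23}R_{13}R_{12}.\tag{5}$$

The other Gauss factor follows from the usual rigidity argument [MO, O].

**Proposition 5.** *Let $J_+^{-s}$ act on $K^\vee$. Then $(J_-^s)^{-1}=u^{\ell}(J_+^{-s})^\dagger u^{-\ell}$. In particular, the coefficients of $(J_-^s)^{-1}$ are operators from $\mathcal A^-$.*

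*Proof.* Take $\xi\in K(F)$ and $\alpha\in K^\vee(F'')$. The $G_v$-invariant functions of positive $u$-weight vanish on the image of one Hall correspondence, and those of negative weight vanish on the image of the other. The weight-zero invariants are bounded on the intersection of a support in $\Phi$ with one in $\Phi^\vee$. Since $X$ is proper over $\operatorname{Rep}/\!/G_v$, the product $\operatorname{Stab}_+^{-s}(\alpha)\operatorname{Stab}_-^s(\xi)$ has compact support.

The pairing of these two classes is therefore a Laurent polynomial in $u$. By localization and multiplicativity of $L$, it equals
$$\langle J_+^{-s}\alpha,\ u^{-\ell}J_-^s\xi\rangle.$$
By Lemma 3(b), this is $O(u^\tau)$ at both $0$ and $\infty$, where
$$\tau=s\cdot(v_2''-v_2)-\tfrac12\big(\ell(F)+\ell(F'')\big).$$
By triangularity, it vanishes unless $v_2''\ge v_2$. If $v_2''\ge v_2$ and $v_2''\ne v_2$, then $\tau$ is irrational, so the polynomial vanishes. If $v_2''=v_2$, only the diagonal blocks contribute, and they give $\langle\alpha,u^{-\ell}\xi\rangle$. ∎

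## 5. Proof of Theorem A

Let $w_N^\pm$ be the framing with $D_i^{\rm in}=\mathbb C^N$, $D_i^{\rm out}=y^{\pm1}\mathbb C^N$ and $g=0$. On $\mathfrak M_n$, let $x$ run over the Chern roots of all the $S_i$, and put $\det=\prod x$. Call a class *homogeneous* if it has a single weight for the scalar subgroup of $G_n$. Every class is a finite sum of homogeneous ones.

**Lemma 6.** *The following statements hold for $\mathcal A_n^+$, and also for $\mathcal A^+_{n,\mathbb F}$ and $\mathcal A^\vee_{n,\mathbb F}$.*

*(a) For homogeneous $a$ there is a constant $d$ with this property. If $s_i+d\le k\le s_i+N-d$ for all $i$, then some class $\beta$ on $X(n,w_N^\pm)$ satisfies*
$$(J_+^s)_{\varnothing\beta}=u^{\rm const}\,\frac{a\det^k}{\prod_x(x-u)^N}.\tag{6}$$

*(b) On the span of finitely many elements, the map $a\mapsto a*\varnothing$ for the framing $w_N^\pm$ is injective when $N$ is large.*

*Proof.* We first treat $K$. Write $X=X(n,w_N^\pm)$, and let $\pi:\mathfrak X(n,w_N^\pm)\to\mathfrak M_n$ forget the framing. We claim that, for suitable $d$,
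$$\Psi j^*\pi^*(a\det\nolimits^k)=\pi^*(a\det\nolimits^k).\tag{7}$$
The argument is the usual uniqueness argument for window extensions.

Stratify $\mathfrak X\smallsetminus X$ by the dimension $n-p$ of the subrepresentation generated by the framing, where $p\ne0$. Each stratum is smooth and retracts onto $X(n-p,w_N^\pm)\times\mathfrak M_p$. Let $\nu$ be the scalar cocharacter of $G_p$. The normal bundle has rank $r_\nu$ and $\nu$-weight one. The interval (2) is
$$\big[s\cdot p+\tfrac12p\cdot Cp,\ \ s\cdot p+N|p|+\tfrac12(2n-p)\cdot Cp\big],\qquad |p|=\textstyle\sum_i p_i.$$

The restriction of the left side of (7) has $\nu$-weights in this interval. The restrictions of $a$ to the spaces $\mathfrak M_{n-p}\times\mathfrak M_p$ have finitely many weights, independent of $N$. So for large $d$, the right side also has weights in the interval.

The difference of the two sides vanishes on $X$. Add the strata one at a time, keeping the union open. If the difference vanishes before a stratum is added, the exact sequence of the pair shows that it is the pushforward of a class $\gamma$ on that stratum. Its restriction to the stratum is $e(\text{normal bundle})\gamma$. The extreme weight components of this Euler class are units. So if $\gamma\ne0$, the restriction has two integer weights at distance at least $r_\nu$. This is impossible in an interval of length $r_\nu$ with irrational endpoints. Hence $\gamma=0$, which proves (7).

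For (a), take $\beta=j^*\pi^*(a\det^k)$ and apply Proposition 4.

For (b), let $i:X^0\hookrightarrow X$ be the locus $B=0$. Then $X$ is a vector bundle over $X^0$, and
$$i^*(a*\varnothing)=\prod_x(y^{\pm1}-x)^N\cdot(\pi^*a)|_{X^0}.$$
The last factor of $T$ acts trivially on $X^0$. The displayed product is monic in $y^{\pm1}$, so multiplication by it is injective. Thus $a*\varnothing=0$ implies $(\pi^*a)|_{X^0}=0$, and hence $j^*\pi^*a=0$. Choose $s$ and $N$ so that (7) holds with $k=0$ on the given span. Then $\pi^*a=0$, so $a=0$.

For $K^\vee$, run the same argument with the larger family of supports pulled back from $\Phi^\vee$ on the base of $\mathfrak M_n$. This proves (b). For (a), we must also lift $\beta$ to the original family of supports. Over $\mathbb F$ we have $\beta=i_*\big(i^*\beta/e(N_{X^0/X})\big)$. Since $X^0$ is proper over the base of $\mathfrak M_n$, this expression defines such a lift. ∎

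By Proposition 4, every coefficient of $J_+^s$ comes from $\mathcal A^+$. Conversely, take $k=0$, all $s_i\ll0$, and $N$ large in (6). The leading coefficient at $u=\infty$ is then $\pm a$. Lemma 6(b) gives faithfulness. This proves Theorem A in the topological theory.

For matrix factorizations, take $\Psi$ to be the window extension used in [COZZ1]. As covectors, take coherent factorizations of $-f$ whose terms have proper support. Lemma 2 and Proposition 4 use only $j^*\Psi=\mathrm{id}$ and the base change, projection and self-intersection formulas, so they remain valid. Identity (7) is now immediate: a factorization on $\mathfrak M_n$ involves finitely many weights, so its twisted pullback satisfies (2) and already lies in the window. The rest of the proof is unchanged. ∎

## 6. Proof of Theorem B

We work over $\mathbb F$. Let $\mathcal A=\mathcal A^-\mathcal A^0\mathcal A^+$ be the span of the products of operators in this order. By (1), it is an $\mathcal A^0$-bimodule.

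### Step 1. The coefficients of $R^s$ lie in $\mathcal A$

Expand $H^{\pm1}$ at $0$ or $\infty$. Since $Q$ and the framings are symmetric, the determinants of tautological bundles cancel from the leading term. The remaining factor is the exponential of a series in power sums. The first framing enters only through the generators of $\mathcal Z$. So the coefficients of $H^{\pm1}$ lie in $\mathcal A^0$.

Now apply (4) and Propositions 4 and 5. The sum over intermediate auxiliary states is finite, because $J_+$ lowers the auxiliary degree. Hence $R_{\alpha\beta}\in\mathcal A((u^{\mp1}))$. Triangularity also gives
$$R_{\varnothing\varnothing}=H_{\varnothing\varnothing},\qquad R_{\varnothing\beta}=H_{\varnothing\varnothing}(J_+)_{\varnothing\beta},\qquad R_{\alpha\varnothing}=(J_-^{-1})_{\alpha\varnothing}H_{\varnothing\varnothing}.\tag{8}$$

### Step 2. $\mathcal A\subset U_s$

Take a one-dimensional auxiliary framing at $i$, with $D^{\rm in}=1$, $D^{\rm out}=t$ and $g=0$. Then
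$$R_{\varnothing\varnothing}=\prod_x\frac{x-u}{tu-x},$$
where $x$ runs over the roots of $V_i$. The constant terms at $\infty$ and $0$ are $(-t^{-1})^{v_i}$ and $(-1)^{v_i}$. For $t=y$, the coefficients of the two logarithms are nonzero multiples of all the $p_k(V_i)$. So $\mathcal A^0\subset U_s$.

By (6) and (8), for each $a\in\mathcal A_n^+$ we have $a\det^k\in U_s$ for large $k$. By (1), the space $U_s\cap\mathcal A_n^+$ is stable under multiplication by power sums of positive and negative degree. It is therefore stable under $\det^{-1}$, and $a\in U_s$. By Proposition 5, the same argument gives $\mathcal A^-\subset U_s$.

### Step 3. $\mathcal A$ is an algebra

It suffices to prove $\mathcal A_m^+\mathcal A\subset\mathcal A$, which we do by induction on $|m|$. For this it is enough to show $ab^\dagger\in\mathcal A$ for homogeneous $a\in\mathcal A_m^+$ and $b\in\mathcal A^\vee_n$.

The definition of $\mathcal A$ involves no slope, so we may take all $s_i\ll0$, and then take $N$ large. By (6) with $k=0$, the leading coefficient of some $(J_+^s)_{\varnothing\beta}$ at $\infty$ is $\pm a$. By (6) with slope $-s$ and $k=N$, together with Proposition 5, the leading coefficient of some $((J_-^s)^{-1})_{\alpha\varnothing}$ at $0$ is $\pm b^\dagger$.

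Write $R=R_{12}(u)$ and $R'=R_{13}(u')$, and expand (5) in $\mathbb F((u^{-1}))((u'))$. For any auxiliary vector $\beta'$ of degree $m$, take the matrix element from $\beta'\otimes\varnothing$ to $\varnothing\otimes\alpha$ in the factors $2,3$.

The right side is a finite combination of products $R'_{\epsilon\varnothing}R_{\gamma\beta'}$. Its coefficients lie in $\mathcal A^-\mathcal A^0\mathcal A\subset\mathcal A$.

The left side is
$$R_{\varnothing,h\beta'}R'_{\alpha\varnothing}+\big(\text{a finite combination of }R_{\varnothing\gamma}R'_{\alpha\epsilon}\text{ with }|\deg\gamma|<|m|\big).$$
Here $h=E(3,2)/E(2,3)$ is the block of $R_{23}$ that preserves the vacuum in the third factor. It is an invertible matrix over $\mathbb F(u,u')$. The terms in parentheses have coefficients in $\mathcal A$, by (8) and induction.

Inverting $h$, we see that $R_{\varnothing\beta}R'_{\alpha\varnothing}$ has coefficients in $\mathcal A$. By (8), so does $(J_+)_{\varnothing\beta}(u)\,(J_-^{-1})_{\alpha\varnothing}(u')$. Its leading coefficient is $\pm ab^\dagger$, which completes the induction.

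Steps 1–3 prove that $U_s=\mathcal A$ for every generic $s$.

### Step 4. Both multiplication maps are injective

Fix $m,n\in\mathbb N^I$. Put $w'=w_N^+$ and $w''=yw_N^-$, so that $w''$ is $w'$ with its incoming and outgoing spaces exchanged. For an arbitrary framing $w$, consider
$$\widehat w=u'w'+w+u''w'',\qquad u'=y^{k'},\quad u''=y^{k''}.$$
Fix finitely many degrees, and take $(k',k'')$ outside finitely many lines. In those degrees $\iota^*$ identifies $\mathbb V(\widehat w)$ with $\mathbb V'\otimes\mathbb V(w)\otimes\mathbb V''$. The pairing becomes the product pairing, twisted by $\prod_{k\ne l}E(k,l)^{-1}$.

For an operator of degree $m-n$, define its *$(m,n)$-symbol* to be the collection of its blocks
$$\mathbb V'_0\otimes\mathbb V(w)_v\otimes\mathbb V''_n\longrightarrow\mathbb V'_m\otimes\mathbb V(w)_v\otimes\mathbb V''_0.$$

By Lemma 2, an element $a\in\mathcal A^+$ lowers none of the three degrees. By adjunction, an element $b^\dagger\in\mathcal A^-$ raises none. So a product of $a$, $h\in\mathcal A^0$ and $b^\dagger$, in any order, has zero symbol unless $\deg b\ge n$.

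If $\deg b=n$, then $a$ must act entirely on the first factor and $b^\dagger$ entirely on the third. Let $S',S''$ be the unframed representations underlying these two factors. Lemma 2 and the formula for the pairing give the relevant blocks:
$$a:\ \varnothing\otimes\xi\otimes\eta\longmapsto E(S',2)E(S',3)\,(a*\varnothing)\otimes\xi\otimes\eta,$$
$$b^\dagger:\ \zeta\longmapsto\big\langle b*\varnothing,\ E(1,S'')^{-1}E(2,S'')^{-1}\zeta\big\rangle_3.$$
The subscript denotes contraction in the third factor.

When $a$ acts first, these blocks contain the extra factors $E(S',S'')$ and $E(S',S'')^{-1}$, which cancel. All other $E$-factors are invertible operators on the source or target of the symbol. They are the same in both orders and do not depend on $a,h,b$, so we remove them. With Koszul signs understood, the symbols become
$$\begin{aligned}ahb^\dagger:&\quad\xi\otimes\eta\longmapsto(a*\varnothing)\otimes h(V)\xi\ \langle b*\varnothing,\eta\rangle,\\ b^\dagger ha:&\quad\xi\otimes\eta\longmapsto\big\langle b*\varnothing,\ h(S'+V+S'')\,\big((a*\varnothing)\otimes\xi\otimes\eta\big)\big\rangle_3.\end{aligned}\tag{9}$$

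These expressions are Laurent polynomials in $u',u''$, and the permitted values of $(u',u'')$ are Zariski dense. So any linear relation among them persists at $u'=u''=1$. At that point the generators of $\mathcal Z$ take the same values for $\widehat w$ as for $w$.

We next show that the substitution in the second line of (9) is invertible. Put $Y=\mathbb V'_m\otimes(\mathbb V''_n)^*$, and let $\mathcal O\subset\operatorname{End}Y$ be the finite dimensional commutative algebra generated by tautological classes. A relation in $\mathcal A^0$ holds on every $\mathbb V(\widehat w)$. By the same density argument, $h(V)\mapsto h(S'+V+S'')$ therefore defines an $\mathcal O$-algebra endomorphism $\vartheta$ of $\mathcal A^0\otimes\mathcal O$.

The map $\vartheta$ translates each generator by an element of $\mathcal O$ or rescales it by a nonzero scalar. So it maps each $\mathcal O$-subalgebra generated by finitely many generators onto itself. Surjective endomorphisms of Noetherian rings are injective. Hence $\vartheta$ is an automorphism, and it induces an automorphism of $\mathcal A^0\otimes Y$.

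Now take a nonzero element of fixed total degree in either triple tensor product. Choose a nonzero component whose $\mathcal A^-$-degree $n$ has maximal $|n|$. Let $m$ be its $\mathcal A^+$-degree, and let $a_k,h_k,b_k$ be the factors of its terms. Only this component contributes to the $(m,n)$-symbol. By (9), the symbol at $u'=u''=1$ is
$$\sum_kh_k\otimes(a_k*\varnothing)\otimes(b_k*\varnothing)\in\mathcal A^0\otimes Y,$$
or the image of this element under $\vartheta$. By Lemma 6(b), it is nonzero for large $N$. Thus both multiplication maps are injective.

### Step 5. The remaining assertions

Let $a\in\mathcal A^+_m$ and $b\in\mathcal A^\vee_n$. By (9), the supercommutator $[a,b^\dagger]$ has zero $(m',n')$-symbol whenever $|n'|\ge|n|$. It belongs to $\mathcal A$, so Step 4 shows that
$$[a,b^\dagger]\in\sum_{|n'|<|n|}\mathcal A^-_{n'}\mathcal A^0\mathcal A^+.$$
Induction on $|n|$ and (1) give $\mathcal A=\mathcal A^+\mathcal A^0\mathcal A^-$. This proves both triangular decompositions.

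It follows that $\mathrm{ev}(U_s)=\mathrm{ev}(\mathcal A^+\mathcal Z)$. Step 4 with $n=v=0$ shows that $\mathrm{ev}$ is injective on $\mathcal A^+\otimes\mathcal Z$.

Finally, consider
$$(\operatorname{Stab}_+^{s'})^{-1}\operatorname{Stab}_+^s=(J_+^{s'})^{-1}J_+^s.$$
In bounded auxiliary degree, Proposition 4 shows that $J_+^s$ changes only across a locally finite set of hyperplanes. The raising wall $R$-matrices are these operators for adjacent chambers, and the general operator is a finite product of them. Their coefficients lie in $\mathcal A^+$, by Proposition 4 and unitriangularity.

Conversely, let all $s_i'\to+\infty$. By Lemma 3(b), $J_+^{s'}\to1$ in the $u^{-1}$-adic topology, uniformly in the first tensor factor. So every coefficient of $J_+^s$ at $\infty$ is a coefficient of a product of wall $R$-matrices. These coefficients span $\mathcal A^+$, by §5. ∎

## 7. Two special cases

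**Nakajima varieties.** Let $Q$ be a tripled quiver with added loops $\varepsilon_i$ and the canonical cubic potential, and take $g=\sum_i\operatorname{tr}(B_i\varepsilon_iA_i)$. Up to normalizing twists, dimensional reduction gives the preprojective Hall algebra and the stable envelopes of Nakajima varieties [P, COZZ1]. Step 1 then places the Maulik–Okounkov algebra inside the doubled Hall algebra. This is the inclusion opposite to Neguț's embedding [N]. That case is due to Zhu [Z1, Z2], whose results are not used above.

**Zero potential.** For $W=0$, the algebra $\mathcal A^+$ consists of all Laurent polynomials symmetric in each colour, with shuffle kernel $E$. Take one vertex, three loops and trivial $T_0$. The kernel is $(x-x')^2$, so $1\in\mathcal A_2^+$ is not generated in degree one. By Theorem B it nevertheless lies in $U_s$. The full Hall algebra in our theorems therefore cannot be replaced by its spherical subalgebra.
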